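\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{Counterexamples to the Kodaira Vanishing\\
in Every Birational Class of Dimension at Least Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{prob}[prop]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem*{conv}{Convention and Notation}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\VV}{\mathcal V}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Crit}{Crit}
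\DeclareMathOperator{\dv}{div}

\begin{document}
\maketitle

\begin{abstract}
In every positive characteristic, we prove that every smooth projective
variety of dimension at least three has a smooth projective birational model
on which the Kodaira vanishing theorem fails. In particular, it fails on
rational threefolds. We also disprove Fujita's freeness conjecture for
rational threefolds, and construct a single threefold on which the vanishing
fails for arbitrarily high multiples of ample divisors.
\end{abstract}

\section{Introduction}\label{S1}

Raynaud \cite{ra} discovered that the Kodaira vanishing theorem is false in
characteristic $p>0$. On surfaces, however, the failure is controlled by the
birational class. By work of Tango and Mukai \cite[Theorem 3]{mu}, a
counterexample is either of general type or quasi-elliptic of Kodaira
dimension one. Fujita's freeness conjecture behaves similarly. It holds for
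surfaces not of general type \cite{sb,ch}, and Gu, Zhang and Zhang \cite{gzz}
found counterexamples of general type.

Xie \cite{xie} looked for a birational criterion of this kind for the
Kawamata-Viehweg vanishing, with a view to the classification of threefolds.
He conjectured that a surface violating it must dominate a Tango curve.
Cascini and Tanaka \cite{ct} disproved this on rational surfaces. Their
examples need a boundary divisor or singularities, so they leave open whether
the Kodaira vanishing itself is governed by the birational class in higher
dimension.

For threefolds there is evidence that it might be. Kawakami and Tanaka proved
the Kodaira vanishing on smooth Fano threefolds \cite{kt1}. They also proved
that $H^1(X,-L)=0$ for nef and big $L$ on any smooth projective threefold not
of general type, when $p>5$ \cite{kt2}. The known counterexamples that are
rational or Fano have higher dimension. The rational ones of Lauritzen and Rao
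\cite{lr} and of Totaro \cite{to} have dimension at least five, growing with
$p$, and Waldron and Witaszek \cite{ww} recently found an irregular Fano
fourfold.

Our main theorem says that from dimension three on, the vanishing fails in
every birational class and in every positive characteristic.

\begin{thm}\label{main}
Let $X_0$ be a smooth projective variety of dimension $n\geq 3$, and let
$m\geq 1$. There are a smooth projective variety $X$, a birational morphism
$X\ra X_0$ and an ample divisor $L$ on $X$ such that
\[ H^1(X,K_X+jL)\neq 0\qquad\text{for all } 1\leq j\leq m. \]
\end{thm}

For instance, $X_0$ may be $\PP^3$, an abelian threefold or a Calabi-Yau
threefold. As far as we know, no rational threefold violating the Kodaira
vanishing was known in any characteristic. Blow-ups of projective space that
do not lift modulo $p^2$ were known \cite{ls,az}, but the absence of a lifting
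does not by itself give any nonvanishing.

The method also applies to Fujita's freeness conjecture, of which a proof over
the complex numbers has recently been announced \cite{oa}.

\begin{thm}\label{fujita}
For all $n\geq 3$ and $m\geq 1$, there are a smooth projective rational
variety $X$ of dimension $n$ and an ample divisor $L$ on $X$ such that
$\OO_X(K_X+jL)$ is not globally generated for any $1\leq j\leq m$.
\end{thm}

In these two theorems $X$ depends on $m$, as it does in the surface examples
of \cite{gzz,zh}. On a fixed surface $S$ there is a constant $m(S)$ with
$H^1(S,K_S+jL)=0$ for all ample $L$ and all $j\geq m(S)$; see \cite{dcf} and
Remark \ref{surf}. Even this weak form of the vanishing is false for
threefolds.

\begin{thm}\label{fixed}
There is a smooth projective threefold $X$ with ample divisors
$L_1,L_2,\dots$, all with the same self-intersection number, such that
\[ h^1(X,K_X+jL_m)\geq m^4\qquad\text{for all } 1\leq j\leq m. \]
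\end{thm}

The idea of Theorem \ref{main} is easiest to see for rational threefolds. We
construct a surface $E$ that violates the vanishing for many multiples of an
ample divisor, and that has a rational quotient by a tame cyclic group $G$.
By a classical trick, $E$ is then a fibre of the rational threefold
$(E\times\PP^1)/G$, so its normal bundle is trivial. Blowing up an ample curve
in this fibre makes the conormal bundle ample, but keeps it within the range
where the vanishing fails on $E$. The nonzero cohomology classes then extend
to the threefold. For arbitrary $X_0$, an equivariant pencil on a $G$-cover of
$X_0$ replaces $E\times\PP^1$.

In \S\ref{S2} we collect the tools. In \S\ref{S3} we construct the surfaces
and prove Theorems \ref{fujita} and \ref{fixed}. The main theorem is proved in
\S\ref{S4}.

\begin{conv}
The ground field $k$ is any algebraically closed field of characteristic
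$p>0$. Varieties are irreducible, but smooth divisors need not be connected.
We write $D\succeq D'$ if $D-D'$ is linearly equivalent to an effective
divisor. A divisor and its pull-back are often denoted by the same letter.
For a rational function $f$ on a smooth variety, $(df)\geq D$ means that $df$
is a nonzero section of $\Omega^1(-D)$.
\end{conv}

\section{Preliminaries}\label{S2}

We use the following known results.

\begin{thm}\label{known}
Let $Y$ be a projective variety.

(i) {\rm (Fujita \cite{fu})} Let $H$ be ample and $\mathcal F$ coherent. There
is an $s_0$ such that $H^i(Y,\mathcal F(sH+D))=0$ for all $i>0$, all
$s\geq s_0$ and all nef Cartier divisors $D$.

(ii) {\rm (Bergh-Rydh \cite[Theorem E]{br}, Cossart-Piltant \cite{cp})} If $Y$
has tame finite quotient singularities, or if $\dim Y=3$, then $Y$ has a
projective resolution that is an isomorphism over the smooth locus.
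\end{thm}

Suppose in (ii) that $Y$ is normal and $\Q$-factorial, and let $g:Y'\ra Y$ be
the resolution. For $H'$ ample on $Y'$, the $\Q$-divisor $H'-g^*g_*H'$ is
$g$-ample and exceptional. Hence:
\begin{equation}\label{eq:ample}
\parbox{0.82\textwidth}{every ample $\Q$-divisor on $Y$ agrees, over the
smooth locus of $Y$, with an ample $\Q$-divisor on $Y'$.}
\end{equation}

On a smooth variety $V$, the Frobenius map $F$ and the sheaf $\BB^1$ of locally
exact $1$-forms fit into the exact sequence of locally free sheaves
\begin{equation}\label{eq:B}
0\ra\OO_V\ra F_*\OO_V\ra\BB^1\ra 0.
\end{equation}
The next criterion is due to Tango and Mukai \cite[Theorem 1]{mu}.

\begin{lem}\label{tango}
Let $V$ be smooth and projective. If $(df)\geq pD$ and $D\succeq A$, then there
is an injection $\OO_V(A)\ra\BB^1$. If moreover $H^0(V,-pA)=0$, then
$H^1(V,-A)\neq 0$.
\end{lem}

\begin{proof}
For a local equation $t$ of $D$, the form $d(f/t^p)$ is regular, closed and
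killed by the Cartier operator. So it is locally exact, and $df$ is a nonzero
section of $\BB^1(-D)$. This gives the injection. For the last assertion,
tensor (\ref{eq:B}) by $\OO_V(-A)$.
\end{proof}

We shall need a substitute for generic transversality.

\begin{defn}
Let $g:V\ra\PP^2$ be a morphism with $V$ smooth. In the three-dimensional
variety of cotangent directions of $\PP^2$, let $\Crit(g)$ be the set of pairs
$(g(v),\xi)$ such that $g^*\xi=0$ at $v$. We call $g$ {\it good} if
$\dim\Crit(g)\leq 1$.
\end{defn}

For example, a morphism from a connected smooth curve is good if it is
constant or has nonzero differential.

\begin{lem}\label{good}
(i) Let $g_i:V_i\ra\PP^2$ be good for $i=1,2$. After composing $g_1$ with a
general automorphism of $\PP^2$, the fibre product $V_1\times_{\PP^2}V_2$ is
smooth of dimension $\dim V_1+\dim V_2-2$.

(ii) Let $V\subset\PP^r$ be smooth and projective of positive dimension. For a
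general net of hyperplanes, the morphism to $\PP^2$ from the blow-up of $V$
along the base locus is good.
\end{lem}

\begin{proof}
(i) The group $\mathrm{PGL}_3$ is transitive on cotangent directions. So a
general translate of $\Crit(g_1)$ misses $\Crit(g_2)$, which means that the two
maps are transversal.

(ii) The base locus $Z$ is empty or smooth of codimension three. The morphism
is smooth along the exceptional divisor $Z\times\PP^2$. The pairs consisting of
a point of $V$ and a hyperplane tangent there form a set of dimension at most
$r-1$. Those whose hyperplane lies in a general net thus form a set of
dimension at most one.
\end{proof}

The remaining two lemmas carry counterexamples from a divisor to the ambient
variety.

\begin{defn}
Let $T$ be a smooth prime divisor on a smooth projective variety $X$, and $M$
a divisor on $T$. We call $T$ {\it exceptional of type $M$} if $T|_T\sim -M$
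and there is an ample divisor $H$ on $X$ with $H|_T\sim cM$ for some integer
$c>0$.
\end{defn}

\begin{lem}\label{blow}
Let $Y$ be smooth and projective of dimension $n\geq 3$, and $T$ a smooth prime
divisor with $T|_T\sim 0$. Let $M=M_1+\dots+M_l$, where the $M_i$ are smooth
divisors on $T$; if $n=3$, we allow $M_l$ to be any integral curve. Assume
that, up to $\Q$-linear equivalence, each $M_i$ is the restriction of a
$\Q$-divisor $\widetilde M_i$ on $Y$, and $M$ is the restriction of an ample
$\Q$-divisor $H_0$. Then there is a birational morphism $X\ra Y$, with $X$
smooth and projective, such that the strict transform of $T$ maps
isomorphically to $T$ and is exceptional of type $M$.
\end{lem}

\begin{proof}
Blow up $M_1$, then the copy of $M_2$ in the strict transform of $T$, and so
on. Call the result $Y'$, and let $Q_i$ be the total transforms of the
exceptional divisors. The centres are Cartier divisors on $T$. So the strict
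transform $T'=T-\sum Q_i$ is isomorphic to $T$, and $Q_i|_{T'}=M_i$. Thus
$T'|_{T'}\sim -M$. Choose rational $\epsilon_i>0$ with $-\sum\epsilon_iQ_i$
ample over $Y$. For $c\gg 0$, the $\Q$-divisor
$cH_0+\sum\epsilon_i(\widetilde M_i-Q_i)$ is ample, and its restriction to $T'$
is $\Q$-linearly equivalent to $cM$. If $M_l$ is smooth, take $X=Y'$.

Otherwise $n=3$, and the last centre has local equations $t=g=0$, where $t$
defines $T$. The blow-up has charts $t=gt'$ and $g=tg'$. It is smooth along
$T'=\{t'=0\}$ and has only isolated hypersurface singularities, so it is
normal. The Cartier divisor $Q_l$ is a $\PP^1$-bundle over $M_l$, hence prime.
Every Weil divisor on $Y'$ is therefore a pull-back from a smooth variety plus
a multiple of $Q_l$, and so is Cartier. Now resolve $Y'$ and use
(\ref{eq:ample}).
\end{proof}

\begin{lem}\label{transfer}
Let $T\subset X$ be exceptional of type $M$.

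(i) If $D$ is a divisor on $X$ with $D|_T$ ample, then there is an ample
divisor $L$ on $X$ with $L|_T\sim D|_T$.

(ii) Assume $H^2(T,K_T+iM)=0$ for all $i\geq 1$. Then for any $m$ there is an
ample divisor $L$ on $X$ such that restriction gives surjections
\[ H^1(X,K_X+jL)\ra H^1(T,K_T+(j+1)M),\qquad 1\leq j\leq m. \]
\end{lem}

\begin{proof}
Put $P=H+cT$, with $H$ and $c$ as in the definition. Then $P|_T\sim 0$, and $P$
is nef.

(i) Choose a rational $\epsilon>0$ with $(D-\epsilon H)|_T$ ample. For
$r\gg 0$ the divisor $D-\epsilon H+rH$ is ample. Then $D-\epsilon H+rP$ is
nonnegative both on curves in $T$ and on all other curves. Hence $L=D+rP$ is
ample.

(ii) By Theorem \ref{known}(i), we can fix $s$ with $sc>m$ such that
$H^2(X,K_X+sH+D)=0$ for all nef $D$. By the proof of (i), we can choose
$r\geq s$ such that $L=rP-T$ is ample. Fix $1\leq j\leq m$ and put
$\mathcal F_i=\OO_X(K_X+jrP-iT)$. Since
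$\mathcal F_{sc}=\OO_X(K_X+sH+(jr-s)P)$, we have $H^2(\mathcal F_{sc})=0$. The
exact sequences
\[ 0\ra\mathcal F_{i+1}\ra\mathcal F_i\ra\OO_T(K_T+(i+1)M)\ra 0 \]
give $H^2(\mathcal F_{j+1})=0$ by descending induction. As
$\mathcal F_j=\OO_X(K_X+jL)$, the sequence for $i=j$ gives the surjection.
\end{proof}

\section{Counterexamples on surfaces and threefolds}\label{S3}

Following Raynaud and Mukai, we use cyclic covers branched along an
inseparable multisection. As in \cite{gzz}, the degree of the multisection is
a large power of $p$. What we need in addition is a suitable group action.

\begin{prop}\label{E}
For every $m\geq 1$ there are a smooth projective surface $E$, a cyclic group
$G$ of order prime to $p$ acting faithfully on $E$, and an ample divisor $A$
with $G$-invariant linear equivalence class, such that the following hold.

(i) There are $f\in K(E)$ and a divisor $D$ with $(df)\geq pD$ and
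$D\succeq mA$.

(ii) $|A|$ has a smooth member, and contains a net that defines a good finite
morphism $E\ra\PP^2$.

(iii) There is a $G$-invariant morphism $\pi:E\ra\PP^2$ with
$K(E)^G=K(\PP^2)$. It is good, and so is its restriction to any smooth curve.

(iv) There is a $z\in K(E)^*$ on which $G$ acts by a faithful character, such
that $\dv z$ is an integral combination of smooth $G$-invariant divisors.
\end{prop}

\begin{proof}
Put $N=2p+1$. Take a power $q$ of $p$ with $q\equiv 1\bmod N$, and put
$\kappa=(q-1)/N$. We take $q$ so large that
\begin{equation}\label{eq:q}
\kappa\geq 4m,\qquad q/p-2\geq\kappa+3m.
\end{equation}
Let $\Gamma$ be the smooth projective plane curve $y^{q+1}=x^q-x$. The map
$x:\Gamma\ra\PP^1$ is cyclic of degree $q+1$. It is totally ramified at the
points $P_c$ over $c\in\PP^1(\FF_q)$, and is \'etale elsewhere. The hyperplane
class $h$ satisfies $h\sim\sum_cP_c\sim(q+1)P_\infty$.

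Let $v$ be the second coordinate on $\Gamma\times\PP^1$, and let
$U=\{v=\infty\}$. Consider the curves
\[ C_1:\ v^q=x,\qquad C_2:\ v=x. \]
They are smooth and disjoint away from the $q+1$ points $(P_c,c)$. At each of
these points there are local coordinates $\tau,\nu$ and a unit $\eta$ such that
the curves are $\nu^q=\eta\tau^{q+1}$ and $\nu=\eta\tau^{q+1}$.

Blow up these points. In the chart $\nu=\tau\mu$, the strict transforms are
$\mu^q=\eta\tau$ and $\mu=\eta\tau^q$. They are smooth and cross transversally
at the origin. Blow up these crossings too. Finally, blow up the $q+1$ points
over a general point $(x_0,v_0)\in\PP^1\times\PP^1$. Call the result $Y$, and
let $e_1,e_2,e_3$ be the total transforms of the exceptional divisors of the
three stages. The strict transforms
\[ C_1'=C_1-qe_1-e_2,\qquad C_2'=C_2-e_1-e_2 \]
are smooth and disjoint. The strict transform $\Phi$ of the union of the
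fibres $P_c\times\PP^1$ misses both of them, and $\Phi\sim h-e_1$.

Let $E$ be the normalization of $Y$ in the extension
\[ w^N=\frac{v^q-x}{v-x}. \]
The right side has divisor $C_1'-C_2'-N\kappa(U-e_1)$. So $E\ra Y$ is a tame
cyclic cover with smooth branch divisor $C_1'+C_2'$, and $E$ is smooth. Write
$C_1'=NR$ and $C_2'=NS$ on $E$. Then
\begin{equation}\label{eq:w}
\dv w=R-S-\kappa(U-e_1).
\end{equation}
The group $G=\mu_{q+1}\times\mu_N$ acts on $E$ by scaling $y$ and $w$. It is
cyclic, because $N$ is odd and $q+1\equiv 2\bmod N$. Its invariant field is
$k(x,v)$.

The surface $Y$ is the blow-up of the product of three ideals. The first two
are locally $(\tau,\nu)$ and $(\tau^2,\nu)$. They are generated by the equation
of $C_2$ together with $y$ and $y^2$ respectively, where $y$ is viewed as a
section of $h$. The third is generated by the forms of bidegree $(1,1)$
vanishing at $(x_0,v_0)$. Hence the three classes
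\[ \Lambda=U+h-e_1,\qquad U+2h-e_1-e_2,\qquad U+h-e_3 \]
are base point free, and together they embed $Y$ in a product of projective
spaces over $\Gamma\times\PP^1$. Adding the very ample class $U+h$, we find
that
\[ A=4U+5h-2e_1-e_2-e_3 \]
is very ample on $Y$. We take its pull-back to $E$, whose class is ample and
$G$-invariant.

(i) Take $f=x$. On $\Gamma$ we have
\[ \dv(dx)=q\sum_cP_c-2(q+1)P_\infty\geq pD_0,\qquad
D_0=\frac qp\sum_cP_c-2(q+1)P_\infty. \]
On $E$, the form $dx=-d(v^q-x)$ also vanishes to order $N-1\geq p$ along $R$,
which dominates $\Gamma$. Thus $(dx)\geq pD$ for
$D=R+D_0\sim R+(q/p-2)h$. By (\ref{eq:w}) we have
$R+\kappa h\succeq\kappa\Lambda$. Also $4\Lambda+3h-A\sim 2\Phi+e_2+e_3$ is
effective. So (\ref{eq:q}) gives
\[ D\succeq\kappa\Lambda+3mh\succeq m(4\Lambda+3h)\succeq mA. \]

(ii) A general member of $|A|$ on $Y$ is smooth and transversal to the branch
divisor, so its preimage is smooth. A general net on $Y$ gives a finite map
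$\psi:Y\ra\PP^2$. The set $\Crit(E\ra\PP^2)$ lies in the union of
$\Crit(\psi)$, $\Crit(\psi|_{C_1'})$ and $\Crit(\psi|_{C_2'})$. Now apply Lemma
\ref{good}(ii).

(iii) Let $\pi$ be induced by the birational projection of $\PP^1\times\PP^1$
from $(x_0,v_0)$. It is a morphism because of the third blow-up, and it is
generically Galois with group $G$. If an irreducible curve is not contracted by
$\pi$, then its degree over its image divides $|G|$, so $\pi$ has nonzero
differential on it. Hence the restrictions to smooth curves are good. It also
follows that $d\pi$ has rank two outside a curve, and has rank zero only over
finitely many points of $\PP^2$. So $\pi$ is good.

(iv) Let $\ell(x,v)$ be a general polynomial of bidegree $(1,1)$, and $C_3$ its
zero divisor on $Y$. Let $U'=\{v=v_1\}$ with $v_1\in k$ general. Then
\[ \dv\frac{v-x}{y}=C_2'+e_2-\Phi-U,\qquad
\dv\frac{v-x}{\ell}=C_2'+e_1+e_2-C_3. \]
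Put
\[ z=w\cdot\frac{v-x}{y}\cdot\Bigl(\frac{v-x}{\ell}\Bigr)^{-\kappa}
(v-v_1)^{-\kappa-1}. \]
The group $G$ acts on $z$ as on $w/y$, hence faithfully. By (\ref{eq:w}), the
terms $U$ and $e_1$ cancel in $\dv z$. What remains is a combination of $R$,
$S$ and the preimages of $e_2,\Phi,C_3,U'$. These four divisors on $Y$ are
invariant, smooth, and transversal to the branch divisor. So their preimages
are smooth and invariant.
\end{proof}

We can now prove Theorem \ref{fixed}. The use of ample divisors of bounded
volume on a power of an elliptic curve goes back to an example of Koll\'ar on
very ampleness \cite[Example 1.5.7]{la}.

\begin{proof}[Proof of Theorem \ref{fixed}]
Let $C$ be an elliptic curve, $J=C\times C$, and $\Theta$ three times the
product principal polarization. A general net in $|\Theta|$ gives a good finite
morphism $J\ra\PP^2$. Take $E$ from Proposition \ref{E} with $m=1$, together
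with the finite morphism in (ii). By Lemma \ref{good}, we may assume that
$J\times_{\PP^2}E$ is smooth. Let $E'$ be one of its connected components. It
is finite over $J$ and separable over $E$, and $\Theta\sim A$ on $E'$. So Lemma
\ref{tango} gives an injection
\begin{equation}\label{eq:theta}
\OO_{E'}(\Theta)\ra\BB^1_{E'}.
\end{equation}
Put $X=E'\times C$, which is finite over $C^3$.

Let $g\in\mathrm{GL}_3(\Z)$ have columns $(m,1,0)$, $(0,m,1)$, $(1,0,0)$. Let
$L_m$ be the pull-back of the product principal polarization of $C^3$ by the
automorphism $(g^t)^{-1}$. Its class is given by the symmetric matrix
$Q=(g^tg)^{-1}$. On $X$ it is ample, and $L_m^3$ does not depend on $m$.

We use the Riemann-Roch and index theorems for abelian varieties
\cite[\S 16]{mum}. They say that a line bundle on $C^3$ with nonsingular
integral symmetric matrix $Q'$ has exactly one nonzero cohomology group. Its
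dimension is $|\det Q'|$, and its degree is the number of negative eigenvalues
of $Q'$.

Fix $1\leq j\leq m$. The matrix of $\Theta-jL_m$ is
$Q'=\mathrm{diag}(3,3,0)-jQ$. The upper left $2\times 2$ block $\Sigma$ of
$Q^{-1}$ has eigenvalues $m^2\pm m+1\geq j$. Moreover
$Q_{33}=\det\Sigma=m^4+m^2+1$. The entry $Q'_{33}=-jQ_{33}$ is negative. Its
Schur complement in $Q'$ is $3I-j\Sigma^{-1}$, whose eigenvalues are at least
$2$. Therefore
\[ h^1(C^3,\Theta-jL_m)\geq m^4. \]

Let $\VV$ be the first higher direct image of $\OO(-jL_m)$ under $C^3\ra J$.
The line bundle has negative degree on the fibres. So its direct image is zero,
and $\VV$ is locally free and compatible with base change. Thus
$h^0(J,\VV(\Theta))\geq m^4$. Pulling back and using (\ref{eq:theta}), we get
$h^0(E',\VV\otimes\BB^1_{E'})\geq m^4$.

We claim that $H^0(E',F^*\VV)=0$. For any nonconstant morphism from a smooth
projective curve $Z$ to $J$, we have
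\[ H^0(Z,\VV)=H^1(Z\times C,-jL_m)=0. \]
Indeed, a product of curves lifts to $W_2(k)$, and such a surface satisfies the
Kodaira vanishing \cite[Corollaire 2.8]{di}. Applying this to the Frobenius
covers of general hyperplane sections of $E'$ proves the claim.

Now tensor (\ref{eq:B}) by $\VV$. With Serre duality and the Leray spectral
sequence, this yields
\[ h^1(X,K_X+jL_m)=h^2(X,-jL_m)=h^1(E',\VV)\geq m^4. \qedhere \]
\end{proof}

\begin{rem}\label{surf}
Dimension three is the least possible in Theorem \ref{fixed}. Suppose that
$H^1(S,-jL)\neq 0$ on a smooth projective surface $S$, with $L$ ample. Then
(\ref{eq:B}) and Serre vanishing give an injection
$\OO_S(p^ejL)\ra\Omega^1_S$ for some $e\geq 1$. With respect to a fixed
polarization, the invertible subsheaves of $\Omega^1_S$ have bounded degree.
So $j$ is bounded in terms of $S$.
\end{rem}

The next surface is a variant of those in \cite{gzz}, where the same kind of
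base point was found. We give a short direct proof of the equivariant statement
that we need.

\begin{prop}\label{Efuj}
For every $m\geq 1$ there is a smooth projective surface $E$ with a faithful
action of a cyclic group $G$ of order prime to $p$, such that $E/G$ is
rational and the following holds. There are $G$-invariant curves $S$, $F_0$ and
$F_\infty$, with $S$ smooth and $F_0$ integral, such that $M=S+F_0$ and
$A=S+F_\infty$ are ample, and $\OO_E(K_E+M+jA)$ is not globally generated for
any $1\leq j\leq m$.
\end{prop}

\begin{proof}
Take a power $q>m+1$ of $p$ and a prime $N>2q$. Take a large integer $b$ such
that $h=(q-1)b-2$ is divisible by $N$. Put $c=h-q+2$. For large $b$ we have
$c-qh/N\geq m$.

Let $\Gamma$ be the smooth completion of $y^{qb-1}=x^q-x$. The function $y$ is
an \'etale coordinate on the affine part. There is one point $\infty$ at
infinity, where $x$ and $y$ have poles of orders $qb-1$ and $q$. So
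$\gamma=y^b/x$ has a simple pole at $\infty$, and $y-\gamma^q=yx^{1-q}$ has
order $qh+1$ there. Thus
\[ y=\gamma^q+\gamma^{-qh}\tau \]
for a uniformizer $\tau$ at $\infty$.

Form a $\PP^1$-bundle over $\Gamma$ with fibre coordinates $u$ over
$\Gamma\setminus\{\infty\}$ and $u'$ over $\Gamma\setminus\{y=0\}$, where
$u=\gamma+\gamma^{-h}u'$. Since $u^q-y=\gamma^{-qh}(u'^q-\tau)$, the curve
$u^q=y$ is smooth and misses the section $u=\infty$. Let $E$ be the
normalization of the bundle in the extension $w^N=u^q-y$. This cover is
branched exactly along those two curves, so $E$ is smooth. Let $R$ and $S$ be
their reduced preimages. Let $F_0$ and $F_\infty$ be the fibres of $E\ra\Gamma$
over $o=(0,0)$ and $\infty$. Then
\[ \dv w=R-qS+(qh/N)F_\infty. \]
Since $R\cdot S=0$ and $S\cdot F_\infty=1$, we get $S^2=h/N>0$. Every component
of every fibre meets $S$. So $M$ and $A$ are ample by the Nakai-Moishezon
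criterion. The fibre $F_0$ has affine equation $w^N=u^q$, and is integral.

The group $G=\mu_{(qb-1)N}$ acts by
\[ \zeta\cdot(x,y,u,w)=(x,\zeta^{qN}y,\zeta^Nu,\zeta^qw). \]
It multiplies $\gamma$ by $\zeta^N$, so the action is regular on both charts.
It is faithful and preserves $S$, $F_0$ and $F_\infty$. Comparing degrees shows
that its invariant field is $k(x,u/y^b)$.

Put $\Delta=o+c\,\infty$, and let $r$ be the point of $R$ over $o$. We show
that every section of $K_E+R+\Delta$ vanishes at $r$. Let
$\alpha\in H^1(\Gamma,-\Delta)$ be the class of the ad\`ele equal to
$\gamma^{q-1}$ at $\infty$ and to $0$ elsewhere. Pull this ad\`ele back to $R$
and subtract the rational function $u^{q-1}$. Over $\infty$, the difference
$\gamma^{q-1}-u^{q-1}$ is divisible by $\gamma^{q-2-h}=\gamma^{-c}$. So the new
ad\`ele is a regular local section of $\OO_R(-\Delta)$ at every point except
$r$. At $r$, the function $u$ is a uniformizer and $\Delta$ has multiplicity
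$q$. Hence the new ad\`ele has exactly a simple pole there.

It follows that the Serre pairing of $\alpha|_R$ with
$s\in H^0(R,K_R+\Delta)$ is zero if and only if $s(r)=0$. The connecting map
$H^0(R,K_R+\Delta)\ra H^1(E,K_E+\Delta)$ is dual to the restriction
$H^1(E,-\Delta)\ra H^1(R,-\Delta)$, and $\alpha|_R$ lies in the image of the
latter. So the pairing is zero whenever $s$ extends to a section of
$K_E+R+\Delta$. This proves the assertion about $r$. Finally,
\[ R+\Delta\sim M+jA+(q-1-j)S+(c-qh/N-j)F_\infty. \]
For $j\leq m$ the last two terms are effective and miss $r$. Hence every
section of $K_E+M+jA$ vanishes at $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fujita}]
Take $E$ from Proposition \ref{Efuj}, and let $G$ act on $\PP^1$ by a faithful
character. By Hilbert's Theorem 90, the quotient $(E\times\PP^1)/G$ is
birational to $E/G\times\PP^1$, so it is rational. The action is free on
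$E\times\mathbb G_m$. Hence $E\times\{1\}$ maps isomorphically onto a fibre $T$
over $\PP^1/G$, which lies in the smooth locus.

Let $Y$ be a resolution as in Theorem \ref{known}(ii). The invariant divisors
$S$, $F_0$ and $A$ descend to $(E\times\mathbb G_m)/G$, so they extend from $T$
to divisors on $Y$. A power of $\OO_E(M)\boxtimes\OO(1)$ descends to an ample
line bundle on the quotient. By (\ref{eq:ample}), Lemma \ref{blow} applies with
$M_1=S$ and $M_2=F_0$. It gives a smooth projective rational threefold $X$ in
which $T\cong E$ is exceptional of type $M$.

By Lemma \ref{transfer}(i), there is an ample divisor $L$ on $X$ with
$L|_T\sim A$. Then $(K_X+jL)|_T\sim K_E+M+jA$, which is not globally generated
for $1\leq j\leq m$. For $n>3$, take $X\times\PP^{n-3}$ with
$\OO_X(L)\boxtimes\OO(1)$.
\end{proof}

\section{Proof of the main theorem}\label{S4}

By Lemma \ref{transfer}(ii), Theorem \ref{main} follows from the next
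statement.

\begin{thm}\label{explicit}
Let $X_0$ be smooth and projective of dimension $n\geq 3$, and let $m\geq 1$.
There are a birational morphism $X\ra X_0$ from a smooth projective variety and
a divisor $T\subset X$, exceptional of some type $M$, such that
\[ H^2(T,K_T+jM)=0\ \ (j\geq 1),\qquad
H^1(T,K_T+jM)\neq 0\ \ (2\leq j\leq m+1). \]
\end{thm}

We first prove a Bertini lemma for invariant sections.

\begin{lem}\label{bertini}
Let a finite group $G$ of order prime to $p$ act on a smooth projective variety
$V$. Let $\rho:V\ra B$ be a morphism whose fibres have pure positive dimension.
Let $\HH$ and $\NN$ be line bundles on $V/G$, with $\HH$ very ample and with
the pull-back of $\NN$ trivial on the fibres of $\rho$. Fix finitely many
smooth divisors on $V$. For $r\gg 0$, let
\[ a\in H^0(V/G,\HH^r),\qquad b\in H^0(V/G,\HH^r\otimes\NN) \]
be general, and view them as sections on $V$. Then:

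(i) the loci $\{a=0\}$ and $\{a=b=0\}$ are smooth of codimensions one and two,
and are transversal to each of the given divisors;

(ii) $a$ and $b$ are linearly independent on every irreducible component of
every fibre of $\rho$, taken with its reduced structure.
\end{lem}

\begin{proof}
(i) Consider the locus of points whose stabilizer is a given subgroup $G'$. The
map $V\ra V/G$ restricts to an unramified map on it. Indeed, functions on this
locus lift locally to $G'$-invariant functions by averaging, and $V/G'\ra V/G$
is \'etale along its image. So any smooth $Z\subset V$ is a finite union of
smooth locally closed pieces that are unramified over $V/G$. Bertini's theorem
holds for unramified maps to projective space in any characteristic
\cite[Th\'eor\`eme 6.3]{jo}. Thus a general $a$ is transversal to each piece,
and hence to $Z$. Apply this to $V$ and to the given divisors. Then apply it to
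their intersections with $\{a=0\}$, using $b$.

(ii) Choose $r_0\geq 0$ such that $\HH^{r_0}\otimes\NN$ is globally generated.
On any component of a fibre, the sections of $\HH^r$ restrict to a space of
dimension at least $r+1$. Those of $\HH^r\otimes\NN$ restrict to a space of
dimension at least $r-r_0+1$. Take $r>r_0+\dim B$. A dimension count over $B$
shows that a general $a$ vanishes identically on no component. The same count
then shows that a general $b$ is proportional to $a$ on no component.
\end{proof}

Whenever we apply this lemma, we also take $r$ so large that
\begin{equation}\label{eq:van}
H^i(V,\HH^{-r}(-D))=0\quad\text{for all } i<\dim V \text{ and all nef } D.
\end{equation}
This is possible by Theorem \ref{known}(i) and Serre duality.

\begin{proof}[Proof of Theorem \ref{explicit}]
Take $E,G,A,\pi,z$ from Proposition \ref{E}, with $m+1$ in place of $m$. We
choose $A$ smooth within its linear system. Let $d=|G|$. By Proposition
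\ref{E}(iv), we can write
\[ \dv z=D_1+\dots+D_l-dD', \]
where $D'$ is invariant and the $D_\nu$ are smooth invariant divisors, possibly
repeated. Thus $z$ is a section of $\OO_E(dD')$ with zero divisor $\sum D_\nu$.

For $2\leq s\leq n-1$, put $B_s=E\times(\PP^1)^{s-2}$, with $G$ acting on the
first factor. Let $A_s$ be the ample divisor on $B_s$ that is the sum of the
pull-backs of $A$ and of the point $0$ in each $\PP^1$. We call these $s-1$
summands and the pull-backs of the $D_\nu$ the {\it marked divisors} on $B_s$.

\begin{step}
We construct smooth projective $G$-varieties $V_s$ of dimension $n$, for
$2\leq s\leq n-1$, with the following properties.
\begin{enumerate}
\item[(a)] There is an invariant morphism $V_s\ra X_0$ with
$K(V_s)^G=K(X_0)$.
\item[(b)] There is an equivariant morphism $V_s\ra B_s$ whose fibres have pure
dimension $n-s$, and each marked divisor has smooth preimage.
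\item[(c)] $H^{s-2}(V_s,-jA_s)=0$ for $j\geq 1$, and
$H^{s-1}(V_s,-jA_s)\neq 0$ for $2\leq j\leq m+1$.
\end{enumerate}
\end{step}

Let $W\ra\PP^2$ be the morphism obtained by blowing up the base locus of a
general net of hyperplane sections of $X_0$. Each fibre is the intersection of
two members of the net. It meets a third member in the base locus, which has
dimension $n-3$. So each fibre has pure dimension $n-2$. The general fibre is
smooth and connected.

By Lemma \ref{good} and Proposition \ref{E}(iii), we may assume that
\[ V_2=W\times_{\PP^2}E \]
is smooth, and that so are the preimages of the marked divisors. It is flat
over $E$ with irreducible general fibre, hence irreducible. Properties (a) and
(b) follow. The map $V_2\ra E$ is generically smooth, so the inequality
$(df)\geq pD$ pulls back to $V_2$. The pull-back of $A$ is effective and
nonzero, so $H^0(V_2,-jA)=0$ for $j\geq 1$. Lemma \ref{tango} now gives (c).

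Suppose that $V_s$ has been constructed and $s\leq n-2$. Apply Lemma
\ref{bertini} to $V_s\ra B_s$ and the preimages of the marked divisors, with
$\NN$ trivial. Let $V_{s+1}\subset V_s\times\PP^1$ be the blow-up of
$\{a=b=0\}$, with $\{a=0\}$ as the fibre over $0$. Then (a) and (b) hold by
the lemma. For $j\geq 1$ we have the exact sequence
\[ 0\ra\HH^{-r}(-jA_s)\boxtimes\OO(-j-1)\ra\OO(-jA_s)\boxtimes\OO(-j)
\ra\OO_{V_{s+1}}(-jA_{s+1})\ra 0. \]
By (\ref{eq:van}), the first term has cohomology only in degree $n+1$. Hence
\[ H^i(V_{s+1},-jA_{s+1})\cong H^{i-1}(V_s,-jA_s)\otimes H^1(\PP^1,\OO(-j))
\qquad(i\leq n-1), \]
which proves (c).

\begin{step}
We construct an equivariant pencil on $V=V_{n-1}$ and remove its base locus.
\end{step}

Write $B=B_{n-1}$ and $A_B=A_{n-1}$. The fibres of $V\ra B$ are curves. The
stabilizers act trivially on the fibres of $\OO_V(-dD')$, since it is a $d$-th
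power of a linearized bundle. So it descends to a line bundle $\NN$ on $V/G$.
Apply Lemma \ref{bertini} with this $\NN$ and the preimages of the marked
divisors. Then $a$ and $bz$ are sections of the same line bundle on $V$, and
$G$ acts on
\[ t=a/(bz) \]
by a faithful character. Put $T_0=\{a=0\}$. It is smooth and connected.

Let $U_0\ra V$ be the blow-up of $\{a=b=0\}$. Let $Q_0$ be its exceptional
divisor and $\Theta_0$ the strict transform of $T_0$. For $\nu=1,\dots,l$, let
$U_\nu\ra U_{\nu-1}$ be the blow-up of the intersection of $\Theta_{\nu-1}$
with the pull-back of $D_\nu$. Let $Q_\nu$ be its exceptional divisor and
$\Theta_\nu=\Theta_{\nu-1}-Q_\nu$ the strict transform. At each stage
$\Theta_\nu\cong T_0$, and the next centre is a smooth invariant divisor on it.
So all the $U_\nu$ are smooth $G$-varieties. Put $U=U_l$.

The divisors $Z_0=\dv b-Q_0$ and $Z_\nu=D_\nu-Q_\nu$ are effective. Each
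$Z_\nu$ is disjoint from $\Theta_\nu$, because we blew up the scheme-theoretic
intersection of two Cartier divisors. On $U$ we have
\[ \dv t=\Theta_l-(Z_0+\dots+Z_l). \]
Hence $t:U\ra\PP^1$ is a morphism. Its fibre over $0$ is $\Theta_l\cong T_0$,
and all the $Z_\nu$ lie over $\infty$.

Let $T$ be a general fibre. The following properties hold for the fibre over
$0$ and are open, so they hold for $T$. It is smooth and connected, it embeds
in $V$ as a member of $|\HH^r|$, and each marked divisor has smooth preimage on
it. Put $M=A_B|_T$, and write $M=M_1+\dots+M_{n-2}$ according to the summands
of $A_B$. The $M_i$ are smooth.

By (\ref{eq:van}), we have $H^i(T,-jM)\cong H^i(V,-jA_B)$ for $i\leq n-2$ and
$j\geq 1$. So (c) and Serre duality on $T$ give
\begin{equation}\label{eq:T}
H^2(T,K_T+jM)=0\ \ (j\geq 1),\qquad H^1(T,K_T+jM)\neq 0\ \ (2\leq j\leq m+1).
\end{equation}

\begin{step}
We show that a positive multiple of $M$ extends to an ample invariant class on
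$U$.
\end{step}

Work over an open subset $B^0\subset B$ on which $\OO(dD')$ is trivial. There
$(a:b)$ defines a morphism from $U_0$ to $B^0\times\PP^1$, which is finite by
Lemma \ref{bertini}(ii). The divisor $\Theta_0$ is the pull-back of a point of
$\PP^1$. So $\OO(\Theta_0)$ is ample and globally generated over $B$.

Suppose that $\OO(\Theta_{\nu-1})$ is globally generated over $B$. The ideal of
the next centre is generated by the equations of $\Theta_{\nu-1}$ and $D_\nu$,
and the latter comes from $B$. So this ideal, twisted by
$\OO(\Theta_{\nu-1})$, is globally generated over $B$. It follows that
$\OO(\Theta_\nu)$ is globally generated over $B$. It is also ample over
$U_{\nu-1}$. By induction, the sum of pull-backs
$\Xi=\Theta_0+\dots+\Theta_l$ is ample over $B$.

Since $T$ misses $\Theta_l$ and all the $Z_\nu$, we have $Q_\nu|_T=D_\nu|_T$
for $\nu\geq 1$. Therefore $\Theta_\nu|_T=\sum_{\lambda>\nu}D_\lambda|_T$, and
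$\Xi|_T=\sum_\nu\nu D_\nu|_T$. For $c\gg 0$, the divisor
\[ H^\sharp=\Xi-\sum_\nu\nu D_\nu+cA_B \]
is ample on $U$. Its class is $G$-invariant, and $H^\sharp|_T\sim cM$.

\begin{step}
We pass to the quotient.
\end{step}

The group $G$ acts freely on $\PP^1\setminus\{0,\infty\}$. So $T$ maps
isomorphically onto a fibre of $U/G\ra\PP^1/G$. This fibre lies in the smooth
locus and has trivial normal bundle. By (a), there is a birational morphism
$U/G\ra X_0$.

The variety $U/G$ is $\Q$-factorial and has tame quotient singularities.
Averaging over $G$ shows that the invariant classes of $H^\sharp$ and of the
summands of $A_B$ descend to $\Q$-divisor classes on it. The first of these is
ample. Let $Y\ra U/G$ be a resolution as in Theorem \ref{known}(ii). By
(\ref{eq:ample}), all the hypotheses of Lemma \ref{blow} hold for $Y$, $T$ and
$M$. That lemma gives $X\ra Y$ in which $T$ is exceptional of type $M$.
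Together with (\ref{eq:T}), this proves Theorem \ref{explicit}, and hence
Theorem \ref{main}.
\end{proof}

Combining Theorem \ref{main} with the results of \cite{mu} and \cite{kt2}
recalled in \S\ref{S1}, we obtain the following sharp statements.

\begin{cor}
Let $X_0$ be a smooth projective variety that is not of general type.

(i) If $p\geq 5$, the Kodaira vanishing theorem holds on all smooth projective
birational models of $X_0$ if and only if $\dim X_0\leq 2$.

(ii) Let $p>5$, $\dim X_0=3$ and $0\leq i\leq 2$. Then $H^i(X,-L)=0$ holds for
all smooth projective birational models $X$ and all ample $L$ on $X$ if and
only if $i\leq 1$.
\end{cor}

The proof of Theorem \ref{main} replaces the surface $E$ by a variety lying
over it. Nonzero cohomology survives this operation, but a base point need not.
This is why Theorem \ref{fujita} is stated only for rational varieties, and it
leaves the following question open.

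\begin{prob}
Does every smooth projective variety of dimension at least three have a smooth
projective birational model on which Fujita's freeness conjecture fails?
\end{prob}

\end{document}
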